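\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\wP}{\widetilde P}
\newcommand{\wE}{\widetilde E}

\begin{document}
\title{On Self-Repelling Walks with an Attractive Tail}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the walk on $\Z$ of Erschler, T\'oth and Werner. It is repelled by its
local time on the two adjacent edges, and attracted, with relative strength $\alpha$,
by its local time on the next two.

For $0\le\alpha<1/3$ and a stationary initial profile, we prove that the displacement
after $n$ steps is of order $n^{2/3}$. When $\alpha>0$ the classical Ray--Knight method
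does not apply, and the bounds known for such processes leave a polynomial gap.
For $\alpha>1/3$, we prove the conjecture of Erschler, T\'oth and Werner: if
$\alpha_{L+1}<\alpha<\alpha_L$, where the $\alpha_L$ are explicit, the walk almost surely
gets stuck on exactly $L+2$ sites.

The first result rests on an order preserving coupling of interacting urns, and the
second on the formation of a barrier of critical height $\log(n)$.
\end{abstract}

\section{Introduction}

\paragraph{Motivation.}
Amit, Parisi and Peliti \cite{APP} introduced the \emph{true self-avoiding walk}, which is
pushed down the gradient of its own local time. In one dimension, its displacement is
expected to be of order $n^{2/3}$, whatever the details of the local interaction.

T\'oth \cite{To} proves a limit theorem on this scale when the walk feels only the two
adjacent edges. T\'oth and Werner \cite{TW} construct the limiting process, Kosygina and
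Peterson \cite{KP} prove functional convergence, and T\'oth and Vet\H o \cite{TV} treat a
version in continuous time. In all these works the sites act as \emph{independent} urns.
The local time is then a Markov chain in the space variable, as in the representation of
Kesten, Kozlov and Spitzer \cite{KKS}. This structure is lost as soon as the interaction
reaches one edge further.

Without it, the best estimates we know of are those of Tarr\`es, T\'oth and Valk\'o
\cite{TTV}. They consider the self-repelling Brownian polymer, started from a stationary
Gaussian profile, and show that its variance lies between $t^{5/4}$ and $t^{3/2}$ in the
sense of Laplace transforms. The corresponding displacement exponents are $5/8$ and $3/4$.

Erschler, T\'oth and Werner \cite{ETW1,ETW2} study the simplest lattice walk of longer
range, in which the next two edges act with a coefficient $\alpha$. They predict the
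exponent $2/3$ for $-1<\alpha<1/3$. For $\alpha>1/3$ the walk can get stuck. Set
\[
\alpha_1=\infty,\qquad \alpha_L=\frac1{1+2\cos(2\pi/(L+2))}\quad\text{for }L\ge2 .
\]
When $\alpha_{L+1}<\alpha<\alpha_L$, they show that the walk gets stuck on $L+2$ sites
with positive probability, and they conjecture that this happens almost surely.
Kious \cite{Ki} proves the conjecture for $L=1$. For general $L$, he proves that the walk
almost surely gets stuck on $L+2$ or $L+3$ sites.

We approach this conjecture with an idea from the work of Asselah, Cirillo, Scoppola
and Scoppola \cite{ACSS} on diffusion limited deposition. It is their mechanism of monopoly: among many attempts, a rare one lifts a
column to a critical height of logarithmic size, and reinforcement then takes over.
Our coupling for the exponent resembles their comparison of a growth process with urns,
in that both preserve an order.

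\paragraph{Model.}
Fix $\alpha\ge0$ and $\beta>0$. We call $\{j-1,j\}$ the edge $j$, and $\ell_n(j)$ the number
of times it has been crossed, in either direction, at time $n$. Given initial values
$\Delta_0\in\R^\Z$, the \emph{stream} at site $x$ is
\begin{equation}\label{stream}
\Delta_n(x)=\Delta_0(x)+\ell_n(x)-\ell_n(x+1)+\alpha\big(\ell_n(x+2)-\ell_n(x-1)\big).
\end{equation}
The walk starts at $X_0=0$ unless otherwise stated. Given $\Delta_0$ and the past,
\[
X_{n+1}=X_n\pm1\quad\text{with probability}\quad
\frac{\exp(\pm\beta\Delta_n(X_n))}{2\cosh(\beta\Delta_n(X_n))}.
\]
The profile is \emph{flat} when $\Delta_0=0$.

Let $M$ be the symmetric matrix on $\Z$ with entries $1-\alpha$ on the diagonal, $-\alpha$
next to it, and $0$ elsewhere. For $\alpha<1/3$ its spectrum lies in
$[1-3\alpha,1+\alpha]\subset(0,\infty)$. We then let $\mu_b$ be the Gaussian law on $\R^\Z$
with constant mean $b$ and covariance $M/\beta$, and we set
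\[
\pi_b(d\Delta)=\frac{\cosh(\beta\Delta(0))}{Z_b}\,\mu_b(d\Delta),\qquad
Z_b=e^{\beta(1-\alpha)/2}\cosh(\beta b).
\]
We write $P_b$ for the law of the process when $\Delta_0$ has law $\pi_b$. We shall see that
the streams seen from the walker are stationary under $P_b$. This is the Gaussian
counterpart of the Gibbs measures of \cite{ETW1}, and the lattice counterpart of the
setting of \cite{TTV}.

\paragraph{Definitions and notation.}
We let $T_N$ be the hitting time of $N$, and $\tau$ the first return time to $0$. We set
\[
S_n=\max_{k\le n}X_k,\qquad X_n^*=\max_{k\le n}|X_k|,\qquad \omega_n=\Delta_n(X_n+\cdot).
\]
Unit vectors are denoted $e_x$. Constants $c,C>0$ depend only on $\alpha$ and $\beta$, and may
change from line to line.

Each site is an urn which records the exits of the walk. Let $l_n(x)$ and $r_n(x)$ count
the steps made from $x$, to the left and to the right, by time $n$. Let $\Theta(x,l,r)$ be
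independent \emph{thresholds}, with $P(\Theta<u)=e^{\beta u}/(2\cosh(\beta u))$. When
$X_n=x$, the walk steps right if and only if
\[
\Delta_n(x)>\Theta\big(x,l_n(x),r_n(x)\big).
\]
No threshold is used twice, so this construction gives the correct law. We force a step
by setting its threshold to $\pm\infty$.

\paragraph{Main Results.}
Our first theorem identifies the exponent below $\alpha=1/3$.

\begin{theorem}\label{th-exponent}
Assume $0\le\alpha<1/3$. For all $n\ge1$,
\begin{equation}\label{res-1}
c\,n^{2/3}\le E_0\big[|X_n|\big]\le E_0[X_n^*]\le C\,n^{2/3}.
\end{equation}
Moreover, for all integers $R\ge1$,
\begin{equation}\label{res-2}
P_0(X_n^*\le R)\le C\exp(-c\,n^2/R^3),
\end{equation}
and $X_n^*=n^{2/3+o(1)}$ almost surely under $P_0$.
\end{theorem}

To our knowledge, these are the first matching bounds for a walk in this universality
class whose urns interact. Above $\alpha=1/3$, we settle the conjecture of \cite{ETW2}.

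\begin{theorem}\label{th-stuck}
Assume that the profile is flat, and that $\alpha_{L+1}<\alpha<\alpha_L$ for some $L\ge1$.
Almost surely, exactly $L+2$ sites are visited infinitely often.
\end{theorem}

\begin{remark}
Theorem~\ref{th-exponent} concerns the stationary profile. We do not obtain the exponent
for the flat profile or for $\alpha<0$, nor a scaling limit. For the variance we obtain
only the lower bound $c\,n^{4/3}$. The values $\alpha=1/3$ and $\alpha=\alpha_L$ are not treated.
\end{remark}

\paragraph{Related Models.}
Several of our tools have been used for other processes.
\begin{itemize}
\item Vertex-reinforced random walk on $\Z$ gets stuck on five sites \cite{PV,Ta1}.
Tarr\`es \cite{Ta2} studies it with a monotone coupling of time-lines, which Kious
\cite{Ki} adapts to the present model. Holmes and Salisbury \cite{HS} compare hitting
times of walks whose exit sequences are ordered. Lemma~\ref{lem-order} below is a discrete
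form of these arguments.
\item For asymmetric exclusion, Bal\'azs and Sepp\"al\"ainen \cite{BS} obtain the exponent
$2/3$ by combining monotonicity, a family of stationary laws with explicit speeds, and a
change of measure. We follow this plan. Our replacement for their second class particle
estimates is Proposition~\ref{prop-back}.
\item The quadratic Lyapunov function of Section~\ref{sec-barrier} is akin to the one of
the replicator equation, used for vertex-reinforced walks in \cite{BT}.
\end{itemize}

\paragraph{Plan.}
Section~\ref{sec-tools} states the key estimates and explains the two scales.
Section~\ref{sec-urns} contains the coupling, and Section~\ref{sec-stat} the stationary
laws. In Section~\ref{sec-step} we estimate the effect of a single step, and deduce that a
tilted walk does not backtrack much. Section~\ref{sec-barrier} deals with the walk on $L+3$
sites. The theorems are proved in Section~\ref{sec-proof}.

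\section{Key Tools and Sketch}\label{sec-tools}

The first tool is an order on the urns. It is here that the sign of $\alpha$ matters.

\begin{lemma}\label{lem-order}
Assume $\alpha\ge0$. Let $X$ and $X'$ start from the same site, with
$\Delta_0\le\Delta_0'$ and $\Theta\ge\Theta'$ pointwise. If $N>X_0$ and $T_N<\infty$, then
$T_N'\le T_N$, and for all $x$
\[
l'_{T'_N}(x)\le l_{T_N}(x),\qquad r'_{T'_N}(x)\le r_{T_N}(x).
\]
For $N<X_0$ the same holds with $X$ and $X'$ exchanged.
\end{lemma}

The second tool is the explicit speed of the tilted walk.

\begin{lemma}\label{lem-stat}
Assume $0\le\alpha<1/3$. Under $P_b$, the chain $n\mapsto\omega_n$ is stationary and ergodic.
With $v(b)=\tanh(\beta b)$, we have $E_b[X_n]=v(b)n$, and $X_n/n\to v(b)$ almost surely.
\end{lemma}

Together they yield our main estimate.

\begin{proposition}\label{prop-back}
Assume $0\le\alpha<1/3$. For any $0<b_0\le1/(2\beta)$, there is $b\in[b_0,2b_0]$ such that
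\begin{equation}\label{back}
\sup_{n\ge0}E_b[S_n-X_n]\le\frac C{b^2}.
\end{equation}
\end{proposition}

For Theorem~\ref{th-stuck}, we use the walk \emph{reflected} in $\{0,\dots,m\}$. It follows
the rule of the model at the interior sites, and steps inwards at $0$ and at $m$.

\begin{proposition}\label{prop-refl}
Assume $\alpha_{L+1}<\alpha<\alpha_L$, and let $m=L+2$. For any starting point and any initial
streams, almost surely the walk reflected in $\{0,\dots,m\}$ crosses one of its edges only
finitely often.
\end{proposition}

\paragraph{Sketch.}
We first explain the exponent heuristically. Raising the tilt $b$ turns some left steps into
right steps. By Lemma~\ref{lem-order}, no such change slows the walk down. Sometimes the
change saves a lot of time: the right step is never retraced, whereas the left step would
have started a long excursion. The first event has probability at least $v$. The mean
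length $B$ of a left excursion bounds the mean backtrack. The two sides of the walker are
nearly independent, so each step contributes at least $c\,vB$ to the time saved. Hence
$v'/v\ge c\,vB$, and since $v\approx\beta b$ we get $B\le C/b^2$. It follows that
\[
E_0[S_n]\le C\big(bn+b^{-2}\big),
\]
and the best choice is $b=n^{-1/3}$.

On $L+3$ sites, the local times have an equilibrium with exactly one unstable direction.
Up to time $n$, the walk makes no step against a stream larger than $C\log(n)$. An imbalance
above this critical height therefore grows forever, and builds a barrier which cuts off one
end. We show that an attempt at reaching this height succeeds with probability $n^{-o(1)}$,
and there are polynomially many attempts.

\section{Comparison of Urns}\label{sec-urns}

Counting the crossings of the edge $x+1$ in both directions gives
\begin{equation}\label{flow}
r_n(x)-l_n(x+1)=\ind_{\{x<X_n\}}-\ind_{\{x<X_0\}}.
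\end{equation}
We call $(x,l,r)$ a \emph{conflict} if both walks leave $x$ with counts $(l,r)$, the walk $X$ to
the right and $X'$ to the left.

\begin{lemma}\label{lem-cross}
Assume that the counts of $X$ at $x$ are $(l,r)$ at time $n$, and that those of $X'$ are
$(l',r')$ at some time, with $l'>l$ and $r'<r$. Then $X$ meets a conflict at $x$ before time $n$.
\end{lemma}

\begin{proof}
Among the first $\min(l+r,l'+r')$ exits from $x$, the walk $X'$ has more left exits than $X$.
The first exit at which this excess appears is a conflict.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem-order}]
We first show that there is no conflict. Otherwise, let $(x,l,r)$ be the first one met by
$X$, say at time $n$, and let $n'$ be the time at which $X'$ meets it. All counts below are
taken at these times. By \eqref{flow}, the two walks have the same values of $\ell(x)$,
$\ell(x+1)$, $l(x+1)$ and $r(x-1)$.

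Suppose that $r'(x+1)<r(x+1)$. Then $X$ has visited $x+1$, and its last exit from there was to
the left. Just before this exit, its counts at $x+1$ were $(l(x+1)-1,r(x+1))$.
Lemma~\ref{lem-cross} gives an earlier conflict, which is absurd. Similarly, suppose that
$l'(x-1)>l(x-1)$. Just before its last exit from $x-1$, the walk $X'$ had counts
$(l'(x-1),r(x-1)-1)$, and we again find an earlier conflict.

By \eqref{flow}, we conclude that $\ell'(x+2)\ge\ell(x+2)$ and $\ell'(x-1)\le\ell(x-1)$. As
$\alpha\ge0$, this gives $\Delta'_{n'}(x)\ge\Delta_n(x)$. So $X'$ steps right if $X$ does, and
$(x,l,r)$ is not a conflict.

Now let $\bar l$ and $\bar r$ be the counts of $X$ at time $T_N$. We show by induction that the
counts of $X'$ stay below $\bar l$ and $\bar r$ up to time $T_N'$. Assume that this holds at a time
when $X'$ is at $x<N$. If $r'(x)=\bar r(x)$, then \eqref{flow} gives $l'(x+1)=\bar l(x+1)+1$,
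which is excluded. Thus $r'(x)<\bar r(x)$, and a right step keeps the bounds. A left step also
keeps them, since otherwise Lemma~\ref{lem-cross} would give a conflict. Summing the counts
gives $T_N'\le T_N$. The case $N<X_0$ follows by reflection.
\end{proof}

\section{Stationary Regime}\label{sec-stat}

In this section and the next, $0\le\alpha<1/3$.

\subsection{Tilted profiles}

By \eqref{stream}, a crossing of the edge $j$ adds $w_j=M(e_j-e_{j-1})$ to the streams. Note that
$w_j(j)=1$ and $w_j(j-1)=-1$.

\begin{proof}[Proof of Lemma~\ref{lem-stat}]
For bounded $F$, the Cameron--Martin formula reads
\[
E_{\mu_b}\big[F(\Delta+w_j)\big]
=E_{\mu_b}\big[F(\Delta)\,e^{\beta(\Delta(j)-\Delta(j-1))-\beta}\big].
\]
It extends to nonnegative $F$, and we deduce
\begin{align*}
E_{\mu_b}\big[e^{\beta\Delta(0)}F(\Delta+w_1)\big]&=E_{\mu_b}\big[e^{\beta\Delta(1)}F(\Delta)\big],\\
E_{\mu_b}\big[e^{-\beta\Delta(0)}F(\Delta+w_0)\big]&=E_{\mu_b}\big[e^{-\beta\Delta(-1)}F(\Delta)\big].
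\end{align*}
The left sides describe a right step and a left step from $\pi_b$. We recentre at the new
position, use the translation invariance of $\mu_b$, and add the two lines. This shows that
$\pi_b$ is stationary. The mean step is $E_{\mu_b}[\sinh(\beta\Delta(0))]/Z_b=\tanh(\beta b)$.

Let $f$ be the indicator of an invariant set, and let $\mathsf T$ be the map which performs a
right step and recentres. A right step always has positive probability, and $\mathsf T$
preserves null sets. Hence $f\circ\mathsf T^n=f$ almost everywhere. Now $\mathsf T^n\Delta$ is a
translate of $\Delta+M(e_n-e_0)$. Its law under $\mu_b$ therefore has a density which is bounded
in $L^2(\mu_b)$, uniformly in $n$. Choose a local function $f'$, with values in $[0,1]$, such that
$\|f-f'\|_2\le\varepsilon$. Then $\|f-f'\circ\mathsf T^n\|_1\le C\varepsilon$, and
$f'\circ\mathsf T^n$ is independent of $f'$ for large $n$. Thus
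$E_{\mu_b}[f]=E_{\mu_b}[f]^2+O(\varepsilon)$, which proves ergodicity.

Finally, $X_n-\sum_{k<n}\tanh(\beta\omega_k(0))$ is a martingale with bounded increments, and the
law of large numbers follows.
\end{proof}

To use the coupling, we need initial streams which increase with $b$. Let $\wP_b$ be the law of
the process with $\Delta_0=\xi+b$, where $\xi$ has law $\pi_0$. Then $\wP_0=P_0$, and for
$0\le b\le1/\beta$
\begin{equation}\label{equiv}
\frac{d\wP_b}{dP_b}=\cosh(\beta b)\,\frac{\cosh(\beta(\Delta_0(0)-b))}{\cosh(\beta\Delta_0(0))}
\in[e^{-2},e^2].
\end{equation}
By Lemma~\ref{lem-order}, both $\max_{k\le n}X_k$ and $\min_{k\le n}X_k$ are stochastically
nondecreasing in $b$ under $\wP_b$. Note also that $X$ and $-X$ have the same law under $P_0$.

\subsection{Two counting estimates}

\begin{lemma}\label{lem-count}
For $b>0$ and $n\ge0$,
\[
P_b(X_k>0\text{ for all }k\ge1)\ge v(b),\qquad E_b[S_n-X_n]\le E_b[\tau;\,X_1=-1].
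\]
\end{lemma}

\begin{proof}
Each site of $[0,X_n)$ has a last visit $k<n$, after which the walk stays on its right up to
time $n$. By stationarity,
\[
v(b)n\le\sum_{i=1}^nP_b(X_1>0,\dots,X_i>0).
\]
We divide by $n$ and let $n\to\infty$. Likewise, the last visit to a site of $(X_n,S_n]$ starts a
left excursion which is not over at time $n$. Hence
$E_b[S_n-X_n]\le\sum_{i=1}^nP_b(X_1=-1,\tau>i)$.
\end{proof}

\section{Estimating the Effect of One Step}\label{sec-step}

Throughout this section $0<b\le1/\beta$. Given streams $\Delta$, let
$p(\Delta)=e^{\beta\Delta(0)}/(2\cosh(\beta\Delta(0)))$. Let $X^+$ and $X^-$ be the walks whose first
step is forced to the right and to the left, all other thresholds being shared. Let $\mathcal E$ be
the event that $X^+$ never returns to $0$, and let $\tau^-$ be the first return time of $X^-$. For an
integer $u\ge1$, set
\[
g(\Delta)=P(\mathcal E\mid\Delta),\qquad d_u(\Delta)=E[\tau^-\wedge u\mid\Delta].
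\]
The event $\mathcal E$ involves only streams and thresholds at positive sites, and $\tau^-$ involves
only those at negative sites. In particular, they are independent given $\Delta$. We apply
Lemma~\ref{lem-order} to walks started at $1$ and at $-1$. It shows that $g$ is nondecreasing in
$\Delta$, and that $d_u$ is nonincreasing.

\subsection{Decoupling the two sides}

\begin{lemma}\label{lem-decouple}
For all $u\ge1$,
\[
E_{\pi_b}\big[p(1-p)\,g\,d_u\big]\ge c\,v(b)\,E_b[\tau\wedge u;\,X_1=-1].
\]
\end{lemma}

\begin{proof}
In this proof, $E$ denotes expectation under $\mu_b$. The Gaussian families $(\Delta(y))_{y\ge1}$ and
$(\Delta(y))_{y\le-1}$ are independent, because $M$ has range one. Let $Y^+$ and $Y^-$ be the
conditional expectations of $\Delta(0)-b$ given each family. Then
\[
\Delta(0)=b+Y^++Y^-+Y^0,
\]
where $Y^0$ is independent of both families. The three variables are centred Gaussians whose laws do
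not depend on $b$. Since $p(1-p)\cosh(\beta\Delta(0))\ge\frac14e^{-\beta|\Delta(0)|}$, we have
\begin{equation}\label{dec-1}
E_{\pi_b}\big[p(1-p)\,g\,d_u\big]\ge c\,E\big[g\,e^{-\beta|Y^+|}\big]\,E\big[d_u\,e^{-\beta|Y^-|}\big].
\end{equation}

For $y\ge1$, the covariance of $Y^+$ and $\Delta(y)$ is $M_{0y}/\beta\le0$. Conditioning on a larger
value of $Y^+$ thus lowers the streams on the right, and $E[g\mid Y^+]$ is a nonincreasing function of
$Y^+$. So is $\ind_{\{Y^+\le0\}}$. Two such functions are nonnegatively correlated under the law of
$Y^+$ tilted by $e^{\beta Y^+}$. Therefore
\[
E\big[g\,e^{-\beta|Y^+|}\big]\ge E\big[g\,e^{\beta Y^+}\ind_{\{Y^+\le0\}}\big]
\ge c\,E\big[g\,e^{\beta Y^+}\big]\ge c\,E\big[g\,e^{\beta\Delta(0)}\big]\ge c\,E_{\pi_b}[p\,g].
\]
In the same way, $E[d_u\mid Y^-]$ and $\ind_{\{Y^-\ge0\}}$ are nondecreasing in $Y^-$, and
\[
E\big[d_u\,e^{-\beta|Y^-|}\big]\ge c\,E\big[d_u\,e^{-\beta Y^-}\big]\ge c\,E_{\pi_b}[(1-p)\,d_u].
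\]
Now $E_{\pi_b}[p\,g]\ge v(b)$ by Lemma~\ref{lem-count}, and
$E_{\pi_b}[(1-p)d_u]=E_b[\tau\wedge u;X_1=-1]$. We insert these bounds in \eqref{dec-1}.
\end{proof}

\subsection{Differentiating in the tilt}

Consider the bounded functional
\[
\Psi_n=\sum_{k=0}^nS_k=\sum_{N\ge1}(n+1-T_N)_+ .
\]

\begin{lemma}\label{lem-deriv}
The function $b\mapsto\wE_b[\Psi_n]$ has a continuous nonnegative derivative, and
\[
\liminf_{n\to\infty}\frac1{n^2}\frac d{db}\wE_b[\Psi_n]\ge c\,v(b)^2\,E_b[\tau;\,X_1=-1].
\]
\end{lemma}

\begin{proof}
Given $\xi$, the probability of a path is a product of $n$ smooth functions of $b$ with bounded
derivatives. Differentiating it gives the Russo type formula
\begin{equation}\label{russo}
\frac d{db}\wE_b[\Psi_n]=2\beta\sum_{k<n}\wE_b\big[p(\omega_k)(1-p(\omega_k))\,\iota_k\big].
\end{equation}
Here $\iota_k$ is the conditional expectation of $\Psi_n$ given the past at time $k$ and a right step,
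minus the one given a left step. Build $X^\pm$ from the streams $\omega_k$ and fresh thresholds, and
denote by $T^\pm_N$ and $S^\pm$ their hitting times and running maxima. Levels which have already been
reached do not contribute, so that
\[
\iota_k=\sum_{N>S_k-X_k}E\Big[(n+1-k-T_N^+)_+-(n+1-k-T_N^-)_+\,\Big|\,\omega_k\Big].
\]
By Lemma~\ref{lem-order}, $T_N^+\le T_N^-$ for all $N\ge1$. Thus $\iota_k\ge0$, and by \eqref{equiv} we
may replace $\wE_b$ by $E_b$ on the right of \eqref{russo}, losing a constant factor.

We claim that, on $\mathcal E$,
\begin{equation}\label{delay}
T_N^-\ge T_N^++\tau^-\qquad\text{for all }N\ge1 .
\end{equation}
Assume that $T_N^-$ is finite. Before reaching $N$, the walk $X^-$ makes at least as many steps as $X^+$
from each positive site, by Lemma~\ref{lem-order}. From the other sites, $X^+$ makes one step, while
$X^-$ makes at least $\tau^-+1$. This proves \eqref{delay}.

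Fix $u$, and take $n\ge6u$ and $k\le n/2$. By \eqref{delay}, each level $N$ with $T_N^+\le n/3$
contributes at least $\ind_{\mathcal E}(\tau^-\wedge u)$. Hence
\[
\iota_k\ge E\big[\ind_{\mathcal E}(\tau^-\wedge u)\,S^+_{\lfloor n/3\rfloor}\,\big|\,\omega_k\big]
-u\,(S_k-X_k).
\]
Under $P_b$, the streams $\omega_k$ have law $\pi_b$. For such streams, the law of $X^+$ is absolutely
continuous with respect to that of $X$, so $S^+_i/i\to v(b)$ almost surely. The law of large numbers
also gives $E_b[\max_{k\le n}(S_k-X_k)]=o(n)$. By bounded convergence, uniformly in $k\le n/2$,
\[
E_b\big[p(\omega_k)(1-p(\omega_k))\,\iota_k\big]\ge\frac{v(b)\,n}3\,E_{\pi_b}\big[p(1-p)\,g\,d_u\big]-o(n).
\]
We sum over $k\le n/2$, apply Lemma~\ref{lem-decouple}, and let $u\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-back}]
By Lemma~\ref{lem-stat} and \eqref{equiv}, $\wE_b[\Psi_n]/n^2\to v(b)/2$. Lemma~\ref{lem-deriv} and
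Fatou's lemma then give
\[
c\int_{b_0}^{2b_0}v(b)^2\,E_b[\tau;X_1=-1]\,db\le\frac{v(2b_0)-v(b_0)}2\le\frac{\beta b_0}2 .
\]
Since $v(b)\ge c\,b$, some $b\in[b_0,2b_0]$ satisfies $E_b[\tau;X_1=-1]\le C/b^2$. We conclude with
Lemma~\ref{lem-count}.
\end{proof}

\section{Growing a Barrier}\label{sec-barrier}

In this section $\alpha_{L+1}<\alpha<\alpha_L$, $m=L+2$, and the walk is reflected in $\{0,\dots,m\}$. Its
edges are $1,\dots,m$, and only the streams at $1,\dots,m-1$ matter. Write
$\alpha=1/(1+2\cos\vartheta)$ with $0<\vartheta<2\pi/3$. The condition on $\alpha$ becomes
\begin{equation}\label{angle}
\frac{2\pi}{m+1}<\vartheta<\frac{2\pi}m .
\end{equation}

\subsection{A quadratic form}

Let $H$ be the symmetric $m\times m$ matrix with $\alpha-1$ on the diagonal, $\alpha$ next to it, and $0$
elsewhere. For $U\in\R^m$, set $\nabla U(x)=U_{x+1}-U_x$. A crossing of the edge $j$ adds $\nabla He_j$ to
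the streams. Let $\mathcal Z$ be the space of vectors with zero sum, let $Q(\delta)=\langle\delta,H\delta\rangle$,
and let $s_j=\sin(2\pi j/(m+1))$. The equilibria $q$ and $q'$ in the next proof are those of \cite{ETW2}.

\begin{lemma}\label{lem-algebra}
\begin{enumerate}
\item[(i)] The matrix $H$ is invertible. There is a probability vector $q$, with positive entries, such
that $Hq=h\ind$ with $h>0$.
\item[(ii)] The vector $s$ is an eigenvector of $H$ with positive eigenvalue, and
$Q(\delta)\le C\langle s,\delta\rangle^2$ on $\mathcal Z$.
\item[(iii)] There is $\delta^\circ\in\mathcal Z$ with $Q(\delta^\circ)>0$ and $\nabla H\delta^\circ\le0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The eigenvalues of $H$ are $2\alpha(\cos(k\pi/(m+1))-\cos\vartheta)$, for $1\le k\le m$. By \eqref{angle},
the first two are positive and the others are negative. The second one has eigenvector $s$. Take $q_j$
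proportional to
\[
2\sin\frac{\vartheta j}2\,\sin\frac{\vartheta(m+1-j)}2
=\cos\Big(\vartheta\Big(j-\frac{m+1}2\Big)\Big)-\cos\frac{\vartheta(m+1)}2 .
\]
This expression is positive for $1\le j\le m$, and vanishes at $0$ and $m+1$. Its image under $H$ is the
constant $-2\alpha(1-\cos\vartheta)\cos(\vartheta(m+1)/2)$, which is positive because
$\pi<\vartheta(m+1)/2<4\pi/3$. This proves (i).

The vector $s$ is antisymmetric and $q$ is symmetric, so $s\in\mathcal Z$ and $q\perp s$. On $s^\perp$, the
form $Q$ has exactly one positive direction, and $Q(q)=h>0$. The $Q$-orthogonal complement of $q$ in
$s^\perp$ is $\mathcal Z\cap s^\perp$. Hence $Q$ is negative there, and (ii) follows.

Let $q'$ be the probability vector proportional to $\sin(\vartheta j/2)\sin(\vartheta(m-j)/2)$. This
expression vanishes at $j=m$, and is positive at $j=m+1$ by \eqref{angle}. The same computation gives
$Hq'=h'\ind-\gamma e_m$, for some $h'$ and some $\gamma>0$. Then $\delta^\circ=q'-q$ satisfies
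$\nabla H\delta^\circ=-\gamma e_{m-1}$ and $Q(\delta^\circ)=\gamma q_m$.
\end{proof}

By (i), the map $\delta\mapsto\nabla H\delta$ is injective on $\mathcal Z$, and is thus a bijection onto
$\R^{m-1}$. We define the \emph{imbalance} $\delta_n\in\mathcal Z$ by $\Delta_n=\nabla H\delta_n$, and we set
$Q_n=Q(\delta_n)$. A crossing of the edge $j$ adds $e_j-q$ to the imbalance.

As in \cite{ETW2}, we keep track of steps against the stream. Let $J_n=|\Delta_n(X_n)|$ if $X_n$ is an
interior site and the step from time $n$ goes against the sign of its stream. Otherwise, let $J_n=0$. Given
the past,
\begin{equation}\label{upstream}
J_n>u\quad\text{with probability at most}\quad e^{-2\beta u}.
\end{equation}
If this step crosses the edge $j$, let $W_n$ be the largest stream pointing away from that edge:
\[
W_n=\max\Big(0,\ \max_{x\ge j}\Delta_n(x),\ \max_{x<j}\big(-\Delta_n(x)\big)\Big).
\]

\begin{lemma}\label{lem-drift}
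For all $n$,
\begin{equation}\label{drift}
Q_{n+1}-Q_n\ge c\,|\delta_n|-C\,(W_n+1).
\end{equation}
Moreover, let $k\le n$ and $\bar J=\max_{k\le i\le n}J_i$. If all edges are crossed between times $k$ and $n$,
then $W_n\le\bar J+1$. If $X_k=0$, then $W_n\le\max(\bar J+1,\max_x\Delta_k(x))$.
\end{lemma}

\begin{proof}
Let $U=H\delta_n$. We have $\langle q,U\rangle=h\langle\ind,\delta_n\rangle=0$. Since $q$ is positive and $H$ is
invertible, $\max U\ge c|\delta_n|$. If the step crosses the edge $j$, then
\[
Q_{n+1}-Q_n=2U_j+Q(e_j-q)\qquad\text{and}\qquad U_j\ge\max U-mW_n .
\]
This gives \eqref{drift}.

Now let $x$ be an interior site. If the walk leaves $x$ to the left at time $i$, then $\Delta_i(x)\le J_i$ and
$\Delta_{i+1}(x)\le J_i+1$. As long as the walk stays strictly on the left of $x$, the stream at $x$ does not
increase. Indeed, only crossings of the edge $x-1$ affect it, each by $-\alpha$. The symmetric statements hold
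on the right of $x$. Both bounds follow by considering the last exit from $x$ since time $k$, if there is one.
\end{proof}

\subsection{The critical height}

\paragraph{Strategy of the proof of Proposition~\ref{prop-refl}.}
Let $\mathcal A$ be the event that every edge is crossed infinitely often. We first find a constant $C_0$ such
that, on $\mathcal A$, the imbalance eventually stays below $C_0\log(n)$. We then show that almost surely it
exceeds this height infinitely often.

\paragraph{Step 1: Staying below the critical height.}
We work on $\mathcal A$, and with $n$ large. By \eqref{upstream}, the Borel--Cantelli lemma and
Lemma~\ref{lem-drift}, almost surely $W_n\le C\log(n)$. Since $|Q_n|\le C|\delta_n|^2$, there is by \eqref{drift}
a constant $C_1$ such that
\begin{equation}\label{runaway}
|Q_n|\ge C_1\log^2(n)\quad\Longrightarrow\quad Q_{n+1}-Q_n\ge c\,|Q_n|^{1/2}.
\end{equation}

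Suppose that $Q_n\ge C_1\log^2(n)$ at some large time. By \eqref{runaway}, this persists, and $Q_n^{1/2}$ grows
linearly. By Lemma~\ref{lem-algebra}(ii), so does $|\langle s,H\delta_n\rangle|$. This quantity has bounded
increments, so $\langle s,H\delta_n\rangle$ eventually keeps its sign. On the other hand, with $U=H\delta_n$,
\[
\langle s,U\rangle=\sum_{i\le m/2}s_i\,(U_i-U_{m+1-i}),\qquad\text{where }s_i>0 .
\]
This sum is at least $-CW_n$ when the edge $1$ is crossed, and at most $CW_n$ when the edge $m$ is crossed. One
of these two edges is therefore crossed only finitely often, which contradicts $\mathcal A$.

Thus $Q_n<C_1\log^2(n)$ for large $n$. Below $-C_1\log^2(n)$, the sequence $Q_n$ increases at the rate
\eqref{runaway}, and a single step lowers it by at most $C\log(n)$. Hence, eventually,
\begin{equation}\label{Qbound}
|Q_n|\le2C_1\log^2(n).
\end{equation}
Suppose now that $|\delta_n|\ge C_0\log(n)$. During the next $\lfloor\log(n)\rfloor$ steps, the imbalance has
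norm at least $(C_0-2)\log(n)$. If $C_0$ is large enough, \eqref{drift} shows that $Q$ gains more than
$5C_1\log^2(n)$ in these steps, which contradicts \eqref{Qbound}. We have shown that, almost surely on
$\mathcal A$,
\begin{equation}\label{critical}
|\delta_n|<C_0\log(n)\qquad\text{for all large }n .
\end{equation}

\paragraph{Step 2: One attempt.}
Let $n$ be large, $A=\log^{1/3}(n)$ and $w=\lfloor\log^2(n)\rfloor$. We say that the attempt at time $n$
\emph{succeeds} if $|\delta_k|>2C_0\log(n)$ for some $k\in[n,n+2w]$. We show that, whatever the past at time $n$,
\begin{equation}\label{attempt}
\text{the attempt succeeds with probability at least }\exp(-CA^2).
\end{equation}
Call a stretch of at most $w$ steps \emph{calm} if $J\le A$ throughout. By \eqref{upstream}, a stretch starting at
a stopping time is calm with conditional probability at least $1/2$.

Assume that the first $w$ steps are calm, and that $|\delta|\le2C_0\log(n)$ during these steps. The $j$-th
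coordinate of the imbalance drops by $q_j$ at each step which avoids the edge $j$. So all edges are crossed within
$C\log(n)$ steps, and from then on $W\le A+1$. If $C_2$ is large enough, \eqref{drift} shows that $Q$ then gains at
least $A$ at each step where $|\delta|>C_2A$. This cannot happen for $w/2$ steps in a row, since
$|Q|\le C\log^2(n)$. Consequently, with probability at least $1/2$, either the attempt succeeds by time $n+w$, or
there is a first time in $[n,n+w]$ at which $|\delta|\le C_2A$.

From that time, we prescribe the path. Let $D=C_3A$, where $C_3$ is a large constant. The walk first goes straight
to $0$, and we call $\delta$ the imbalance on arrival. It then follows a loop from $0$ which crosses each edge $j$ a
positive even number of times, equal to
\[
t\,q_j+D\delta^\circ_j-\delta_j+O(1).
\]
Such a loop exists if $t$ is a large enough multiple of $A$. The prescribed path has $O(A)$ steps, and all streams
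along it are $O(A)$. Its probability is therefore at least $\exp(-CA^2)$. At its end, the walk is at $0$ and the
imbalance is $D\delta^\circ+O(1)$. By Lemma~\ref{lem-algebra}(iii), all streams are then at most $C$, and
$Q\ge cD^2$.

With probability at least $1/2$, the next $\lfloor w/2\rfloor$ steps are calm. During these steps $W\le A+1$, by
Lemma~\ref{lem-drift}. If $C_3$ is large enough, \eqref{drift} gives inductively
$Q_{k+1}-Q_k\ge c\,Q_k^{1/2}$. So $Q^{1/2}$ grows linearly, and $|\delta|$ exceeds $2C_0\log(n)$ within $C\log(n)$
steps. This proves \eqref{attempt}.

\paragraph{Step 3: Many attempts.}
For large $i$, the attempts at the times $n=i^2$ use disjoint time intervals, and
\[
\sum_i\exp\big(-C\log^{2/3}(i^2)\big)=\infty .
\]
By L\'evy's conditional Borel--Cantelli lemma, almost surely infinitely many of them succeed. In view of
\eqref{critical}, the event $\mathcal A$ has probability zero. Proposition~\ref{prop-refl} is proved.\qed

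\section{Proof of Theorems \ref{th-exponent} and \ref{th-stuck}}\label{sec-proof}

It is enough to prove Theorem~\ref{th-exponent} for large $n$.

\paragraph{Proof of the upper bound in \eqref{res-1}.}
Take $b$ from Proposition~\ref{prop-back}, with $b_0=n^{-1/3}$. By symmetry, monotonicity, \eqref{equiv} and
Lemma~\ref{lem-stat},
\[
E_0[X_n^*]\le2E_0[S_n]\le2\wE_b[S_n]\le2e^2E_b[S_n]\le C\big(bn+b^{-2}\big)\le Cn^{2/3}.
\]

\paragraph{Proof of \eqref{res-2}.}
Set $U(j)=\alpha(\ell_n(j-1)+\ell_n(j+1))-(1-\alpha)\ell_n(j)$. Then
\[
\Delta_n(x)-\Delta_0(x)=U(x+1)-U(x),\qquad\sum_jU(j)=-(1-3\alpha)n .
\]
Let $\Xi(\Delta)$ be the maximum of $|\sum_{y\in I}\Delta(y)|$ over all intervals $I\subset[-2R-1,2R+1]$. On
$\{X_n^*\le R\}$, the function $U$ is supported in $[-R,R+1]$, and $|U|\le\Xi(\omega_0)+\Xi(\omega_n)$. On this event,
\[
(1-3\alpha)n\le(2R+2)\big(\Xi(\omega_0)+\Xi(\omega_n)\big).
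\]
Under $\mu_0$, the streams at even sites are i.i.d.\ centred Gaussians, and so are those at odd sites. The maximal
inequality gives $\mu_0(\Xi\ge u)\le C\exp(-cu^2/R)$. By the Cauchy--Schwarz inequality, a bound of the same form
holds for $\pi_0$. Since $\omega_0$ and $\omega_n$ both have law $\pi_0$, we obtain \eqref{res-2}.

The almost sure statement follows from \eqref{res-2}, the upper bound in \eqref{res-1} and the Borel--Cantelli
lemma along $n=2^i$, since $X_n^*$ is nondecreasing.

\paragraph{Proof of the lower bound in \eqref{res-1}.}
By \eqref{res-2} and symmetry, there is $\varepsilon>0$ such that $P_0(S_n\ge\varepsilon n^{2/3})\ge1/4$. Take $b$
from Proposition~\ref{prop-back}, with $b_0=Kn^{-1/3}$. By monotonicity,
$\wP_b(S_n\ge\varepsilon n^{2/3})\ge1/4$. By \eqref{back} and \eqref{equiv}, we can fix $K$ so large that
\[
\wP_b\Big(S_n-X_n\ge\frac\varepsilon2n^{2/3}\Big)\le\frac C{\varepsilon K^2}\le\frac1{16}.
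\]
As above, $\wE_b[S_n]\le Cn^{2/3}$. By monotonicity, $\wE_b[-\min_{k\le n}X_k]\le E_0[X_n^*]\le Cn^{2/3}$. Hence, for
a large enough constant $K'$, the event
\[
G=\Big\{X_n\ge\frac\varepsilon2n^{2/3},\ X_n^*\le K'n^{2/3}\Big\}
\]
satisfies $\wP_b(G)\ge1/8$.

Its conditional probability $f(\Delta_0)$ depends only on the streams in $I=[-K'n^{2/3},K'n^{2/3}]\cap\Z$. Let
$\rho$ be the density, with respect to $\mu_0$, of the shift of $\mu_0$ by $b\ind_I$. Then
\[
E_{\mu_0}[\rho^4]=\exp\big(6\beta b^2\langle\ind_I,M^{-1}\ind_I\rangle\big)
\le\exp\Big(\frac{6\beta b^2|I|}{1-3\alpha}\Big)\le C .
\]
In particular, $E_{\pi_0}[\rho^2]\le C$. The shift changes $\cosh(\beta\Delta(0))$ by a factor at most $e$. Thus
\[
\frac18\le\wP_b(G)\le e\,E_{\pi_0}[f\rho]\le C\,P_0(G)^{1/2}.
\]
So $P_0(G)\ge c$, and $E_0[|X_n|]\ge c\,n^{2/3}$. This completes the proof of Theorem~\ref{th-exponent}.\qed

\paragraph{Proof of Theorem~\ref{th-stuck}.}
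We use the theorem of Kious \cite{Ki}: for the flat profile and $\alpha_{L+1}<\alpha<\alpha_L$, almost surely the
set of sites visited infinitely often has $L+2$ or $L+3$ elements.

In the second case, there are integers $k$ and $a$ such that, from time $k$ on, the walk stays in
$\{a,\dots,a+L+2\}$ and crosses each edge of this interval infinitely often. Fix $k$ and $a$, and condition on the
past at time $k$. Any finite path in the interval is at most as likely for the walk as for the reflected walk with
the same position and streams. On paths which stay in the interval, the law of the walk is therefore dominated by
that of the reflected walk. By Proposition~\ref{prop-refl}, the event in question has probability zero. We conclude
by taking the union over $k$ and $a$.\qed

\begin{thebibliography}{99}
\bibitem{APP} D.~J. Amit, G. Parisi, L. Peliti. Asymptotic behavior of the ``true'' self-avoiding walk.
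\emph{Phys. Rev. B} 27 (1983).
\bibitem{ACSS} A. Asselah, E.~N.~M. Cirillo, B. Scoppola, E. Scoppola. On diffusion limited deposition.
arXiv:1505.03892.
\bibitem{BS} M. Bal\'azs, T. Sepp\"al\"ainen. Order of current variance and diffusivity in the asymmetric simple
exclusion process. \emph{Ann. of Math.} 171 (2010).
\bibitem{BT} M. Bena\"im, P. Tarr\`es. Dynamics of vertex-reinforced random walks. \emph{Ann. Probab.} 39 (2011).
\bibitem{ETW1} A. Erschler, B. T\'oth, W. Werner. Some locally self-interacting walks on the integers.
arXiv:1011.1102.
\bibitem{ETW2} A. Erschler, B. T\'oth, W. Werner. Stuck walks. \emph{Probab. Theory Related Fields} 154 (2012).
\bibitem{HS} M. Holmes, T.~S. Salisbury. A combinatorial result with applications to self-interacting random walks.
\emph{J. Combin. Theory Ser. A} 119 (2012).
\bibitem{KKS} H. Kesten, M.~V. Kozlov, F. Spitzer. A limit law for random walk in a random environment.
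\emph{Compositio Math.} 30 (1975).
\bibitem{Ki} D. Kious. Stuck walks: a conjecture of Erschler, T\'oth and Werner. \emph{Ann. Probab.} 44 (2016).
\bibitem{KP} E. Kosygina, J. Peterson. Convergence of rescaled ``true'' self-avoiding walks to the T\'oth--Werner
``true'' self-repelling motion. Preprint (2025).
\bibitem{PV} R. Pemantle, S. Volkov. Vertex-reinforced random walk on $\Z$ has finite range. \emph{Ann. Probab.} 27
(1999).
\bibitem{Ta1} P. Tarr\`es. Vertex-reinforced random walk on $\Z$ eventually gets stuck on five points.
\emph{Ann. Probab.} 32 (2004).
\bibitem{Ta2} P. Tarr\`es. Localization of reinforced random walks. Preprint (2011).
\bibitem{TTV} P. Tarr\`es, B. T\'oth, B. Valk\'o. Diffusivity bounds for 1D Brownian polymers. \emph{Ann. Probab.} 40
(2012).
\bibitem{To} B. T\'oth. The ``true'' self-avoiding walk with bond repulsion on $\Z$: limit theorems.
\emph{Ann. Probab.} 23 (1995).
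\bibitem{TV} B. T\'oth, B. Vet\H o. Continuous time `true' self-avoiding random walk on $\Z$. \emph{ALEA} 8 (2011).
\bibitem{TW} B. T\'oth, W. Werner. The true self-repelling motion. \emph{Probab. Theory Related Fields} 111 (1998).
\end{thebibliography}

\end{document}
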